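\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bA}{\mathbf A}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\adj}{adj}

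\begin{document}

\title[Smooth local isometric embeddings]{Smooth local isometric embeddings of four- and five-dimensional manifolds in the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isometric embedding, local solvability, double characteristics, normally hyperbolic trapping, Nash-Moser iteration}

\begin{abstract}
We study the local isometric embedding problem for $C^\infty$ metrics. We prove that every Riemannian manifold of dimension $n=4$ or $5$ embeds smoothly and isometrically into $\R^{n(n+1)/2}$ near each of its points. The target dimension is optimal, and there is no assumption on the curvature. For general $n\geq4$, we show that $n(n+1)/2+\lfloor n/2\rfloor-2$ dimensions suffice. We construct an embedding of flat space whose linearization has only normally hyperbolic trapping at its multiple characteristics, and then combine tame estimates at the trapped set with a Nash-Moser iteration, as Hintz and Vasy did for waves on Kerr-de Sitter space.
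\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{EqEmb}
\Phi(u)=g,\qquad \Phi(u)_{ij}:=\pa_iu\cdot\pa_ju,
\end{equation}
for a map $u$ from a neighborhood of $0\in\R^n$ to $\R^N$, where $g$ is a given metric. This is a system of $J_n=n(n+1)/2$ equations. Schl\"afli conjectured that it is locally solvable for $N=J_n$, and Janet \cite{Janet} and Cartan \cite{Cartan} proved this for real analytic $g$. For smooth $g$, the existence theorems known to us with $N=J_n$ require $n\leq4$ together with a condition on the curvature. We remove the condition for $n=4$, and we settle the case $n=5$.

\begin{thmi}\label{ThmJanet}
Let $g$ be a $C^\infty$ Riemannian metric on a manifold of dimension $4$, resp.\ $5$. Then every point has a neighborhood which admits a $C^\infty$ isometric embedding into $\R^{10}$, resp.\ $\R^{15}$.
\end{thmi}

A count of Taylor coefficients shows that these dimensions cannot be lowered, see \cite{GR}. Theorem~\ref{ThmJanet} is a special case of a result valid in all dimensions $n\geq4$ and in all signatures.

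\begin{thmi}\label{ThmGeneral}
Let $n\geq4$ and
\[
N=\frac{n(n+1)}2+\Bigl\lfloor\frac n2\Bigr\rfloor-2.
\]
Let $g$ be a $C^\infty$ pseudo-Riemannian metric on an $n$-dimensional manifold, and equip $\R^N$ with a constant metric which has as many negative directions as $g$. Then every point has a neighborhood which admits a $C^\infty$ isometric embedding into $\R^N$.
\end{thmi}

For example, every smooth $4$-dimensional spacetime is locally a submanifold of $10$-dimensional Minkowski space. Our argument does not reach $N=J_n$ for $n\geq6$, and it does not apply for $n=2,3$; see Remarks~\ref{RmkLow} and \ref{RmkHigh}.

We turn to earlier work. For surfaces in $\R^3$, the type of the equation is governed by the Gauss curvature. Lin \cite{Lin1,Lin2} obtained embeddings of finite regularity when the curvature is non-negative or changes sign cleanly; we refer to Han and Hong \cite{HanHong} for further results. For $n\geq3$, Bryant, Griffiths and Yang \cite{BGY} reduced the linearization of \eqref{EqEmb} to an $n\times n$ first order system and studied its characteristic variety. They embedded $3$-manifolds into $\R^6$ near points where the Einstein tensor has rank at least $2$. Nakamura and Maeda \cite{NM} and Goodman and Yang \cite{GY} proved the local solvability of non-linear systems of real principal type. This covers $n=3$ with non-vanishing curvature, and $n=4$ under a genericity condition on the curvature. Poole \cite{Poole} treated $n=3$ when the curvature vanishes but its derivative does not. Chen, Clelland, Slemrod, Wang and Yang \cite{CCSWY} gave a proof for $n=3$ by means of symmetric positive systems, and their paper contains an account of the subject. For $n\geq5$, the obstacle has been that the characteristic variety has singular points, see \cite{BGY} and Han and Khuri \cite{HK}, so that the theory of real principal type does not apply.

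With more room, Nash's method \cite{Nash} gives smooth local embeddings of all metrics for $N=J_n+n$, see \cite{Greene,GR}. Gromov \cite{Gromov} and De Leo \cite{DeLeo} studied the inversion of the linearization at generic maps below this dimension, reaching roughly $J_n+n-\sqrt{n/2}$. The excess over $J_n$ in Theorem~\ref{ThmGeneral} is less than $n/2$.

Our analytic strategy comes from the work of Hintz and Vasy \cite{HV} on quasilinear waves near Kerr-de Sitter black holes, where the null-geodesic flow has normally hyperbolic trapping \cite{WZ}. They showed that if the skew-adjoint part of the operator has a favorable sign at the trapped set, one has an estimate there which is as strong as a real principal type estimate \cite[\S4.3]{HV}. This estimate is tame in the coefficients, and can thus be used in a Nash-Moser iteration. We regard the singular points of the characteristic variety as a trapped set. In \cite{HV} the sign is supplied by a weight; here it is supplied by the third derivatives of the embedding, which we are able to choose. The algebraic input is a construction of positive functionals on quartic forms which goes back to Hilbert, and which we take from Blekherman \cite{Blekherman}.

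In \S\ref{SecOverview} we describe the proof, state the linear theorem on which it rests, and give the plan of the paper.

\section{Overview of the proof and the linear result}\label{SecOverview}

After rescaling, every smooth metric is close to a constant metric $g_0$. It therefore suffices to find \emph{one} embedding $u_0$ of $g_0$, even a formal one, near which the linearization of $\Phi$ is solvable with tame estimates. As in \cite{BGY}, the linearized equation reduces to a system of $m=J_n+n-N$ equations for $n$ unknowns,
\begin{equation}\label{EqP}
Pv=\sum_{i=1}^nP_i(x)\pa_iv+P_0(x)v=f.
\end{equation}
Here and below, the $P_i$ are real $m\times n$ matrices which are smooth and bounded with all derivatives, and $\|P\|_{C^k}$ denotes the sum of their $C^k$ norms. Solvability follows from estimates for $P^*$, and $iP^*$ has the real principal symbol
\[
\ell(x,\xi)=\sum_{i=1}^n\xi_iP_i(x)^T\colon\R^m\to\R^n.
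\]

Where $\ell$ has a two-dimensional kernel, the relevant part of the symbol is a $2\times2$ matrix of functions. We write $\{f_1,f_2\}=H_{f_1}f_2=\sum_i(\pa_{\xi_i}f_1\,\pa_{x_i}f_2-\pa_{x_i}f_1\,\pa_{\xi_i}f_2)$, keeping this order of the factors for matrices. For
\[
\sigma=\begin{pmatrix}\sigma_1&\sigma_2\\ \sigma_3&\sigma_4\end{pmatrix},\qquad \beta_{ij}=\{\sigma_i,\sigma_j\},
\]
we put
\begin{equation}\label{EqInv}
\fd=(\beta_{14}+\beta_{23})^2-4\beta_{13}\beta_{24},\qquad
\Pf=\beta_{12}\beta_{34}-\beta_{13}\beta_{24}+\beta_{14}\beta_{23}.
\end{equation}
Thus $\Pf$ is the Pfaffian of $(\beta_{ij})$, and $\fd$ is the discriminant of the quadratic form
\begin{equation}\label{EqForm}
\R^2\ni z\mapsto\{(\sigma z)_1,(\sigma z)_2\}=\beta_{13}z_1^2+(\beta_{14}+\beta_{23})z_1z_2+\beta_{24}z_2^2.
\end{equation}

\begin{defn}\label{DefAdm}
For $\omega\in\Sph$, let $K=\ker\ell(0,\omega)$ and $K'=\ker\ell(0,\omega)^T$. We call $P$ \emph{admissible} if every $\omega$ is of one of the following types, and only finitely many $\omega$ are of type (H).
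\begin{itemize}
\item[(E)] $K=0$.
\item[(R)] $K=\R a_1\neq0$, and there is $v_1\in K'$ with $\pa_\xi(v_1^T\ell a_1)\neq0$ at $(0,\omega)$.
\item[(H)] $K$ has a basis $a_1,a_2$, and there are $v_1,v_2\in K'$ such that the matrix $(v_\alpha^T\ell a_\gamma)_{\alpha,\gamma=1,2}$ satisfies $\fd>0$ and $\Pf\neq0$ at $(0,\omega)$.
\end{itemize}
\end{defn}

We write $B_\delta=\{|x|<\delta\}$, and $\|\cdot\|_s$ for the norm of $H^s(\R^n)$.

\begin{thmi}\label{ThmLinear}
Let $P^0$ be admissible. Then there are $\delta,\eps>0$, $d\in\mathbb N$ and constants $C_s$ with the following property. If $\|P-P^0\|_{C^d}\leq\eps$, $s\geq2$ is an even integer, and $f\in H^s(\R^n;\R^m)$, then there is $v\in H^s(\R^n;\R^n)$ with $Pv=f$ in $B_\delta$ and
\begin{equation}\label{EqTame}
\|v\|_0\leq C_s\|f\|_0,\qquad \|v\|_s\leq C_s\bigl(\|f\|_s+\|P\|_{C^{d+s}}\|f\|_0\bigr).
\end{equation}
\end{thmi}

The two conditions in (H) have different roles. Multiplying $\sigma$ by its adjugate produces the scalar symbol $\det\sigma$, whose Hamilton vector field vanishes on $\{\sigma=0\}$. Hence there is trapping over $B_\delta$, however small $\delta$ is. The condition $\fd>0$ says that the subprincipal symbol has non-real eigenvalues there, which gives an $L^2$ estimate as in \cite[\S4.3]{HV}. (For the role of the subprincipal symbol in scalar problems with double characteristics, see e.g.\ \cite{MU}.) On $H^s$, this positivity only survives in a neighborhood of $\{\sigma=0\}$ which shrinks as $s\to\infty$. The additional condition $\Pf\neq0$ makes the trapping normally hyperbolic. This lets us control everything outside the shrinking neighborhood, so that $\delta$ and $\eps$ are independent of $s$ and the non-linear problem has $C^\infty$ solutions.

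The second fundamental form of an embedding of flat space amounts to a functional on quartic forms which is non-negative on squares. For $n\geq4$ there are enough such functionals to make $\ell(0,\cdot)$ generic. With our choice of $N$, the kernel of $\ell(0,\omega)$ then has dimension at most $1$, except for finitely many $\omega$ when $n$ is odd. To obtain $\fd>0$ at all exceptional $\omega$ at once, we first take the cubic term of $u_0$ to be a plane wave. The forms \eqref{EqForm} then factor over $\R$, so each $\fd$ is a square.

The paper is organized as follows. In \S\ref{SecMicro} we prove Theorem~\ref{ThmLinear}, treating directions of type (R) in \S\ref{SubsecR}, the trapping in \S\ref{SubsecH}, and the tame estimate in \S\ref{SubsecTame}. In \S\ref{SecFlat} we construct $u_0$. In \S\ref{SecSolve} we carry out the iteration and prove Theorems~\ref{ThmJanet} and \ref{ThmGeneral}.

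\section{Microlocal estimates}\label{SecMicro}

We fix an admissible operator $P^0$. The point of the following estimate is that $\delta_1$ and $\eps$ do not depend on the size of the terms of order $0$.

\begin{prop}\label{PropL2}
There are $\delta_1,\eps>0$ and $k_0\in\mathbb N$ such that for every $M$ there is $C$ with the following property. Suppose that $\|P-P^0\|_{C^1}\leq\eps$, $\|P\|_{C^{k_0}}\leq M$, and that $R=r(x,D)$, where $r$ is an $m\times n$ matrix of symbols of order $0$ with $|\pa_x^\alpha\pa_\xi^\gamma r|\leq M\la\xi\ra^{-|\gamma|}$ for $|\alpha|+|\gamma|\leq k_0$. Then
\begin{equation}\label{EqL2}
\|\psi\|_0\leq C\bigl(\|(P+R)^*\psi\|_0+\|\psi\|_{-1/2}\bigr),\qquad\psi\in\CIc(B_{\delta_1};\C^m).
\end{equation}
\end{prop}

\subsection{Multipliers}\label{SubsecMult}

All symbols constructed below are smooth functions of $x$, of $\xi\neq0$, and of the values $P_1(x),\ldots,P_n(x)$. Their Poisson brackets are therefore continuous functions of $\xi$ and of the $1$-jet
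\[
\fj=\bigl(x,(P_i(x))_{i\geq1},(\pa P_i(x))_{i\geq1}\bigr),
\]
which lies in a finite-dimensional space. Let $\fj_0$ be the jet of $P^0$ at $x=0$, and let $\cJ$ be a compact neighborhood of $\fj_0$.

A \emph{multiplier} is a real $n\times m$ matrix $\rho$ of such symbols, homogeneous of degree $0$ in $\xi$, for which $\rho^T\ell$ is symmetric. For a complex $n\times m$ matrix $b$ and $a\in\C^m$, put
\[
\fm[\rho]=\operatorname{Re}\bigl\la(\{\rho^T,\ell\}+2i\rho^Tb)a,a\bigr\ra.
\]
This is linear in $\rho$, and is a continuous function on the compact set
\[
\cK=\{(\fj,\omega,b,a)\colon\fj\in\cJ,\ \omega\in\Sph,\ |b|\leq M',\ |a|=1,\ \ell a=0\}.
\]

\begin{lemma}\label{LemMult}
One can choose $\cJ$ such that for every $M'$ there is a multiplier $\rho$ with $\fm[\rho]>0$ on $\cK$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{PropL2}, given Lemma~\ref{LemMult}]
Choose $\delta_1$ and $\eps$ such that the jets of $P$ over $B_{3\delta_1}$ lie in $\cJ$. With $\Op$ the Weyl quantization, write $L=i(P+R)^*=\Op(\ell+b)$. Then $b$ has order $0$, and $|b|\leq M'$ with $M'$ depending only on $M$. Take $\rho$ from the lemma. By compactness, there are $C_1,c>0$ such that
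\[
\fm[\rho]+C_1|\xi|^{-2}|\ell a|^2\geq c|a|^2
\]
for all $\fj\in\cJ$, $\xi\neq0$, $|b|\leq M'$ and \emph{all} $a\in\C^m$. Multiply $\rho$ by a scalar cutoff which is $1$ for $|x|\leq2\delta_1$, $|\xi|\geq1$, and is supported in $|x|<3\delta_1$, $\xi\neq0$. Modulo operators of order $-1$,
\[
\Op(\rho)^*L=\Op\Bigl(\rho^T\ell+\frac1{2i}\{\rho^T,\ell\}+\rho^Tb\Bigr),
\]
and $\Op(\rho^T\ell)$ is symmetric. The sharp G\aa rding inequality for systems \cite[\S18.1]{Hormander} thus gives
\[
\operatorname{Re}\bigl(2i\la L\psi,\Op(\rho)\psi\ra\bigr)+C_1\|L\psi\|_{-1}^2\geq c\|\psi\|_0^2-C\|\psi\|_{-1/2}^2,
\]
which implies \eqref{EqL2}. We have only used the calculus for a fixed range of orders. The constants therefore depend on a number $k_0=k_0(n)$ of derivatives of the symbols, and these are bounded in terms of $M$.
\end{proof}

To prove the lemma, let $\omega_0$ be of type (R) or (H), and let $k=\dim K\in\{1,2\}$. Complete $a_1,\ldots,a_k$ to a basis of $\R^m$, and choose $v_{k+1},\ldots,v_m$ such that in the block decomposition
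\[
(v_\alpha^T\ell a_\gamma)_{\alpha,\gamma\leq m}=\begin{pmatrix}\ell_{11}&\ell_{12}\\ \ell_{21}&\ell_{22}\end{pmatrix},
\]
with $\ell_{11}$ of size $k\times k$, the block $\ell_{22}$ is invertible at $(\fj_0,\omega_0)$. The other three blocks vanish there. Let $V$ be the matrix with rows $v_\alpha^T$, and let $\pi a=a'$ denote the first $k$ coordinates of $a$ in the basis $(a_\gamma)$. Near $(\fj_0,\omega_0)$, define
\begin{gather*}
\sigma=\ell_{11}-\ell_{12}\ell_{22}^{-1}\ell_{21},\qquad T=(I,-\ell_{12}\ell_{22}^{-1})V,\\
p=|\xi|^{1-k}\det\sigma,\qquad q=|\xi|^{1-k}(\adj\sigma)T,
\end{gather*}
where $\adj\sigma=1$ if $k=1$. Then $T\ell=\sigma\pi$ and $q\ell=p\pi$. At $(\fj_0,\omega_0)$ we have $\sigma=0$ and $d\sigma=d\ell_{11}$, so $\sigma$ inherits the conditions of Definition~\ref{DefAdm}. If $\ell a=0$, the last $m-k$ coordinates of $a$ are $-\ell_{22}^{-1}\ell_{21}a'$, and hence $|a|\leq C|a'|$.

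Let $\Gamma$ be a real symmetric $k\times k$ matrix of symbols of degree $0$, supported near $\omega_0$. Then $\rho_\Gamma=q^T\Gamma\pi$ is a multiplier, since $\rho_\Gamma^T\ell=p\,\pi^T\Gamma\pi$. If $\ell a=0$, differentiation of $q\ell=p\pi$ gives $q(\pa\ell)a=(\pa p)a'$ for every first order derivative $\pa$. Therefore
\begin{equation}\label{EqComm}
\fm[\rho_\Gamma]=-\la(H_p\Gamma)a',a'\ra+\operatorname{Re}\bigl\la\Gamma(\{q,\ell\}+2iqb)a,a'\bigr\ra\quad\text{on }\cK.
\end{equation}
The last term is bounded by $C(1+M')|\Gamma|$.

\subsection{Real principal type directions}\label{SubsecR}

\begin{lemma}\label{LemR}
Let $\omega_0$ be of type \textup{(R)}. There are an open neighborhood $O$ of $\omega_0$ and a choice of $\cJ$ such that, for every $M'$, some multiplier $\rho$ satisfies $\fm[\rho]\geq0$ on $\cK$, with strict inequality for $\omega\in O$.
\end{lemma}

\begin{proof}
Let $\vartheta=\pa_\xi p(\fj_0,\omega_0)\neq0$, and put $\phi=\vartheta\cdot x+r_0^2-|\omega-\omega_0|^2$, where $\omega=\xi/|\xi|$. The function $H_p\phi$ is independent of $r_0$, and equals $|\vartheta|^2$ at $(\fj_0,\omega_0)$. Choose $r_0>0$ and then $\cJ$ so small that for $\fj\in\cJ$ we have $|\vartheta\cdot x|\leq r_0^2/2$, and $H_p\phi\geq|\vartheta|^2/2$ when $|\omega-\omega_0|\leq2r_0$. Then $\phi\geq0$ implies $|\omega-\omega_0|<2r_0$, and $\phi>0$ on $O=\{|\omega-\omega_0|<r_0/2\}$. Let $\Gamma=-e^{-\tau/\phi}$ for $\phi>0$, and $\Gamma=0$ otherwise. By \eqref{EqComm},
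\[
\fm[\rho_\Gamma]\geq\bigl(c\tau\phi^{-2}-C(1+M')\bigr)e^{-\tau/\phi}\quad\text{where }\phi>0.
\]
As $\phi$ is bounded, it suffices to take $\tau$ large.
\end{proof}

\subsection{Normally hyperbolic trapping}\label{SubsecH}

\begin{lemma}\label{LemH}
Let $\omega_0$ be of type \textup{(H)}, and let $O'$ be a neighborhood of $\omega_0$. There are an open neighborhood $O\subset O'$ of $\omega_0$ and a choice of $\cJ$ such that, for every $M'$, some multiplier $\rho$ supported in $O'$ satisfies $\fm[\rho]>0$ on $\cK\cap\{\omega\in\overline O\}$.
\end{lemma}

\begin{proof}
Expanding the brackets, we find
\begin{equation}\label{EqS}
\{\adj\sigma,\sigma\}=S,\qquad\{\det\sigma,\sigma\}=\tfrac12(\sigma S+S'\sigma),
\end{equation}
where
\[
S=\begin{pmatrix}-\beta_{14}-\beta_{23}&-2\beta_{24}\\2\beta_{13}&\beta_{14}+\beta_{23}\end{pmatrix},\qquad
S'=\begin{pmatrix}\beta_{23}-\beta_{14}&2\beta_{12}\\-2\beta_{34}&\beta_{14}-\beta_{23}\end{pmatrix}.
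\]
These matrices have eigenvalues $\pm\sqrt\fd$ and $\pm\sqrt{\fd-4\Pf}$, respectively. Let $S_0,S_0'$ be their values at $(\fj_0,\omega_0)$. The map $z\mapsto\frac12(zS_0+S_0'z)$ on $2\times2$ matrices has the four eigenvalues
\[
\tfrac12\bigl(\pm\sqrt\fd\pm\sqrt{\fd-4\Pf}\bigr).
\]
Since $\fd>0$ and $\Pf\neq0$, neither this map nor $S_0$ has an eigenvalue in $i\R$. This is the normal hyperbolicity of $\{\sigma=0\}$.

For a real linear vector field with no eigenvalue in $i\R$, there is a quadratic form whose derivative along the field is positive definite: take the difference of Lyapunov forms on the unstable and stable subspaces. We thus obtain a symmetric matrix $\Gamma_*$ with $\Gamma_*S_0+S_0^T\Gamma_*>0$, and a quadratic form $G_1(z)$ whose derivative along $\frac12(zS_0+S'_0z)$ is positive definite. The form $G_2(z)=G_1(z)+c_0|z|^2$ has the same property for small $c_0>0$, and $G_1,G_2$ vanish simultaneously only at $z=0$. We evaluate $G_i$ at $z=\sigma/|\xi|$. By \eqref{EqS},
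\[
H_p(\sigma/|\xi|)=\tfrac12(\sigma S+S'\sigma)+\mathcal O(|\sigma|^2)\quad\text{at }|\xi|=1.
\]
Hence, in a neighborhood of $(\fj_0,\omega_0)$,
\begin{equation}\label{EqEscape}
H_pG_i\geq c|\sigma|^2,\qquad|G_i|\leq C|\sigma|^2,\qquad\Gamma_*S+S^T\Gamma_*>0.
\end{equation}
Choose $\cJ$, $O$ and a cutoff $\chi(\omega)$, supported in $O'$ and equal to $1$ near $\overline O$, such that \eqref{EqEscape} holds on $\cJ\times\operatorname{supp}\chi$. None of these choices involves $M'$. For $\tau\in\mathbb N$, let
\[
\Gamma_0=\chi\Gamma_*,\qquad\Gamma_1=-\chi\,(G_1^{2\tau+1}+G_2^{2\tau+1})I.
\]

We now work on the compact set $\cK\cap\{\omega\in\overline O\}$. By \eqref{EqComm} and \eqref{EqEscape},
\[
\fm[\rho_{\Gamma_1}]\geq\bigl(c(2\tau+1)-C(1+M')\bigr)|\sigma|^2(G_1^{2\tau}+G_2^{2\tau}),
\]
with $c,C$ independent of $\tau$. We fix $\tau$ so large that this is non-negative, and positive where $\sigma\neq0$. Where $\sigma=0$, we have $q=0$ and $\pa q=(\pa\adj\sigma)T$. Also $T(\pa\ell)a=(\pa\sigma)a'$, since $T\ell=\sigma\pi$ and $\ell a=0$. Hence $\{q,\ell\}a=Sa'$ at such points, and
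\[
\fm[\rho_{\Gamma_0}]=\operatorname{Re}\la\Gamma_*Sa',a'\ra>0.
\]
By compactness, $\rho=\rho_{\Gamma_0}+C_2\rho_{\Gamma_1}$ has the required property for large $C_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemMult}]
Apply Lemma~\ref{LemH} to the directions of type (H), with disjoint sets $O'$, and let $O_H$ be the union of the resulting sets $O$. The directions outside $O_H$ which are not of type (E) form a compact set of directions of type (R). Cover it by finitely many neighborhoods from Lemma~\ref{LemR}, with union $O_R$. Shrink $\cJ$ so that $\ell$ is injective for $\fj\in\cJ$ and $\omega\notin O_H\cup O_R$. Given $M'$, let $\rho_H$ and $\rho_R$ be the sums of the corresponding multipliers. On $\cK$, we have $\fm[\rho_R]\geq0$ everywhere, $\fm[\rho_H]>0$ for $\omega\in O_H$, and $\fm[\rho_R]>0$ on the compact set where $\omega\notin O_H$. So we can take $\rho=\rho_H+C_3\rho_R$ with $C_3$ large.
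\end{proof}

\subsection{Tame estimates}\label{SubsecTame}

\begin{proof}[Proof of Theorem~\ref{ThmLinear}]
Take $\delta_1,\eps,k_0$ from Proposition~\ref{PropL2}, and let $d=k_0+1$. Throughout, $\|P-P^0\|_{C^d}\leq\eps$. For $\psi$ supported in $B_{3\delta}$, the Sobolev and H\"older inequalities give $\|\psi\|_{-1/2}\leq C\delta^{1/2}\|\psi\|_0$. Using \eqref{EqL2} with $R=0$, we can thus fix $\delta<\delta_1/3$ such that, uniformly in $P$,
\begin{equation}\label{EqInj}
\|\psi\|_0\leq C\|P^*\psi\|_0,\qquad\psi\in\CIc(B_{3\delta}).
\end{equation}

Fix an even $s\geq2$, and let $\Lambda=\Lambda(D)$ be the differential operator with symbol $(1+\mu^{-2}|\xi|^2)^{s/2}$. We claim that there are $C_s$ and $\mu_s\geq1$ such that
\begin{equation}\label{EqDual}
\|\Lambda^{-1}\varphi\|_0\leq C_s\|\Lambda^{-1}P^*\varphi\|_0,\qquad\varphi\in\CIc(B_\delta),
\end{equation}
whenever $\mu\geq\mu_s$ and $\|P\|_{C^{d+s}}\leq\mu^s$.

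By interpolation, $\|P\|_{C^{d+j}}\leq C_s\mu^j$ for $0\leq j\leq s$. By the Leibniz formula, $\Lambda P\Lambda^{-1}=P+R$, where $R$ has the left symbol
\[
r(x,\xi)=\sum_{0<|\alpha|\leq s}\frac1{\alpha!}\,D_x^\alpha P(x,\xi)\,\frac{\pa^\alpha\Lambda(\xi)}{\Lambda(\xi)},
\]
and $P(x,\xi)$ is the left symbol of $P$. The coefficients of $D_x^\alpha P$ are $\mathcal O(\mu^{|\alpha|-1})$ in $C^{k_0}$, while $|\pa^\gamma(\pa^\alpha\Lambda/\Lambda)|\leq C(\mu+|\xi|)^{-|\alpha|-|\gamma|}$. Therefore Proposition~\ref{PropL2} applies to $R$, with $M$ depending only on $s$. The same bounds give
\begin{equation}\label{EqRSmall}
\|R^*\|_{L^2\to H^{-1}}=\|R\|_{H^1\to L^2}\leq C_s\mu^{-1}.
\end{equation}
For $\psi=\Lambda^{-1}\varphi$ we have $(P+R)^*\psi=\Lambda^{-1}P^*\varphi$. Choose $\chi,\chi'\in\CIc(B_{2\delta})$ with $\chi'=1$ on $B_\delta$ and $\chi=1$ near $\operatorname{supp}\chi'$. Then $(1-\chi)\psi=(1-\chi)\Lambda^{-1}\chi'\Lambda\psi$. At a fixed distance from the diagonal, the kernel of $\Lambda^{-1}$ and its derivatives are exponentially small in $\mu|x-y|$, so
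\begin{equation}\label{EqTail}
\|(1-\chi)\psi\|_1\leq C_s\mu^{-1}\|\psi\|_0.
\end{equation}

If the claim is false, there is a sequence of $(\mu,P,\varphi)$ with $\mu\to\infty$, $\|\psi\|_0=1$ and $\|(P+R)^*\psi\|_0\to0$. By \eqref{EqTail}, $\|\chi\psi\|_0\to1$ and $\|(P+R)^*\chi\psi\|_0\to0$. So \eqref{EqL2} bounds $\|\chi\psi\|_{-1/2}$ from below. Along a subsequence, $\chi\psi$ converges weakly in $L^2$, and strongly in $H^{-1/2}$, to some $\psi_\infty\neq0$ supported in $\overline{B_{2\delta}}$. We may also assume that $P\to P_\infty$ in $C^1(\overline{B_{3\delta}})$. By \eqref{EqRSmall}, $P_\infty^*\psi_\infty=0$. But \eqref{EqInj} holds for $P_\infty$, and it extends to $\psi_\infty$ by Friedrichs' lemma on mollifiers. This contradiction proves \eqref{EqDual}.

Now let $f\neq0$, and define $\mu$ by
\[
\mu^s=\mu_s^s+\|P\|_{C^{d+s}}+\|f\|_s/\|f\|_0.
\]
By \eqref{EqDual}, $|\la\varphi,f\ra|\leq C_s\|\Lambda f\|_0\|\Lambda^{-1}P^*\varphi\|_0$ for $\varphi\in\CIc(B_\delta)$. The Hahn-Banach theorem yields $v$, which we may take real, with $Pv=f$ in $B_\delta$ and $\|\Lambda v\|_0\leq C_s\|\Lambda f\|_0$. The norm $\|\Lambda\cdot\|_0$ is equivalent to $\|\cdot\|_0+\mu^{-s}\|\cdot\|_s$, uniformly in $\mu\geq1$. Hence $\|v\|_0+\mu^{-s}\|v\|_s\leq C_s\|f\|_0$, which gives \eqref{EqTame}.
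\end{proof}

\section{An embedding of flat space}\label{SecFlat}

From now on, $n\geq4$, $N$ is as in Theorem~\ref{ThmGeneral}, and
\[
m=J_n+n-N=\lceil n/2\rceil+2.
\]
Thus $m=n$ for $n=4,5$, and $m<n$ for $n\geq6$. Let $g_0$ be a constant non-degenerate metric on $\R^n$. The dot product in \eqref{EqEmb} is the direct sum of $g_0$ and the Euclidean metric on $\R^{N-n}$. We sum over repeated upper and lower indices.

\subsection{The second fundamental form}\label{SubsecGauss}

Let $\cQ$ be the space of real symmetric $n\times n$ matrices. We write $A(\xi,\eta)=A^{ij}\xi_i\eta_j$, and identify $A$ with the polynomial $A(\xi,\xi)$, so that $AB$ denotes a quartic form. We call a linearly independent tuple $\bA=(A_1,\ldots,A_m)\in\cQ^m$, with span $E$, \emph{flat} if there is a linear functional $\lambda$ on quartic forms such that the bilinear form $\lambda(AB)$ on $\cQ$ is positive semidefinite with null space $E$. In this case there is a surjection
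\begin{equation}\label{EqH}
H\colon\cQ\to\R^{N-n},\qquad\ker H=E,\qquad H(A)\cdot H(B)=\lambda(AB).
\end{equation}
Write $H(A)=A^{ij}H_{ij}$ with $H_{ij}=H_{ji}$. Then $\lambda_{ijkl}:=H_{ij}\cdot H_{kl}=\lambda(\xi_i\xi_j\xi_k\xi_l)$ is symmetric in all four indices. This is the Gauss equation for a flat metric.

\begin{lemma}\label{LemFlat}
The set of flat tuples has non-empty interior in $\cQ^m$.
\end{lemma}

\begin{proof}
Let $m'=\min(m,n-1)$. Let $\zeta\in\R^n$ be a random vector with independent entries, where $\zeta_1,\ldots,\zeta_{m'}$ are uniform signs, $\zeta_n=1$, and any remaining entries are Gaussian. Let $\lambda_0(F)$ be the expectation of $F(\zeta)$. The quadratic monomials other than $\xi_1^2,\ldots,\xi_{m'}^2$ give linearly independent random variables. So the null space of $\lambda_0(AB)$ is
\[
E'=\operatorname{span}\{\xi_i^2-\xi_n^2\colon i\leq m'\}.
\]
For $n\geq6$, we take $\lambda=\lambda_0$ and $E=E'$.

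For $n=4,5$, we subtract a point evaluation, as in \cite{Blekherman}. The monomials $\xi_n^2$ and $\xi_i\xi_j$, $i<j$, form an orthonormal basis of $\cQ/E'$. Their number $n_*$ is $7$, resp.\ $11$. Let $A_*$ be their sum, and put
\[
\lambda(F)=\lambda_0(F)-n_*^{-1}F(1,\ldots,1).
\]
By the Cauchy-Schwarz inequality, $\lambda(A^2)\geq0$, with equality precisely on $E=E'+\R A_*$. The common complex zeros of $E'$ are the multiples of the vectors $(\pm1,\ldots,\pm1)$. At these vectors, $A_*$ is a sum of an odd number of signs, and so it does not vanish.

In all cases, a basis $A_1,\ldots,A_m$ of $E$ cuts out a set of codimension $m$ in $\C^n$, and is therefore a regular sequence. So the kernel of the map $\cQ^m\ni(B_l)\mapsto\sum_lA_lB_l$ consists of the Koszul relations only, and has dimension $\binom m2$. These relations are present for every independent tuple, so the rank of the map is constant near $\bA$. The annihilator of its range, which contains $\lambda$, thus varies continuously. Each tuple near $\bA$ therefore lies in the null space of $\tilde\lambda(AB)$ for some $\tilde\lambda$ near $\lambda$. This form is still positive definite on a fixed complement of $E$, so the tuple is flat.
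\end{proof}

\begin{rmk}\label{RmkLow}
For $n=2,3$, non-negative quartic forms are sums of squares by Hilbert's theorem, so $\lambda$ has to be a sum of point evaluations. The elements of $E$ then have a common zero, and the analogue of Lemma~\ref{LemFlat} with $m=n$ fails.
\end{rmk}

For $\bA\in\cQ^m$, let $\ell_\bA(\xi)a=\sum_la_lA_l\xi$, and let $\Sigma_k\subset\Sph$ be the set where $\dim\ker\ell_\bA=k$. If $\bA$ is independent and we identify $\R^m$ with $E$, the kernels of $\ell_\bA(\omega)$ and of its transpose are
\[
K=\{A\in E\colon A\omega=0\},\qquad K'=\{v\colon A(\omega,v)=0\text{ for all }A\in E\}.
\]
Finally, let $Z\subset\C P^{n-1}\times\C P^{n-1}$ be the variety of pairs $(\eta,w)$ with $A_l(\eta,w)=0$ for all $l$.

\begin{lemma}\label{LemGeneric}
Almost every $\bA\in\cQ^m$ has the following properties.
\begin{enumerate}
\item $\Sigma_k$ is empty for $k\geq3$, $\Sigma_2$ is finite, and $\Sigma_1$ has measure zero. For $\omega\in\Sigma_1$, there are $A\in K$ and $v\in K'$ with $Av\neq0$.
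\item For $\omega\in\Sigma_2$, there is a plane in $K'$ on which a basis of $K$ restricts to two binary quadratic forms with non-zero resultant.
\item $Z$ is smooth and irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\omega$, the linear map $\bA\mapsto\ell_\bA(\omega)$ is onto the $n\times m$ matrices. By Sard's theorem, $\ell_\bA|_{\Sph}$ is transversal to all manifolds of matrices of fixed rank, for almost every $\bA$. Then $\Sigma_k$ has codimension $k(n-m+k)$, which for $k=2$ equals $2\lfloor n/2\rfloor\geq n-1$. At $\omega\in\Sigma_1$, with $K=\R A$, transversality means that $\dot\xi\mapsto A(\dot\xi,\cdot)$ maps $T_\omega\Sph$ onto the dual of $K'\neq0$. This proves (1).

For even $n$, the set $\Sigma_2$ is empty, so in (2) we may assume that $n$ is odd. Then the manifold $\cY=\{(\bA,\omega)\colon\omega\in\Sigma_2\}$ has the same dimension as $\cQ^m$. It is an affine bundle over the set of pairs $(\omega,\ell)$ with $\operatorname{rank}\ell=m-2$, via $\ell=\ell_\bA(\omega)$. Along a fiber, $\ker\ell\subset\R^m$ and $K'=\ker\ell^T$ are fixed, and one may add to each $A_l$ any symmetric matrix which annihilates $\omega$. For almost every $(\omega,\ell)$ we have $\omega\notin K'$, and then such a matrix can have any restriction to a given plane in $K'$. The resultant is thus a non-zero polynomial on the fiber. Hence (2) fails only on a null subset of $\cY$, whose projection to $\cQ^m$ is a null set.

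The symmetric bilinear forms define a linear system on $\C P^{n-1}\times\C P^{n-1}$ without base points, and the associated map $(\eta,w)\mapsto\eta w^T+w\eta^T$ is finite. Since $2n-2-m\geq1$, Bertini's theorem \cite[III.10.9, III.10.9.1]{Hartshorne}, applied $m$ times, gives (3) for all complex tuples outside a proper algebraic subset. This subset meets $\cQ^m$ in a null set.
\end{proof}

We fix a flat tuple $\bA$ with these properties, and $H$ as in \eqref{EqH}. For real vectors $\eta,w$ representing a point of $Z$, there is a unique $\nu(\eta,w)\in\R^{N-n}$ with
\begin{equation}\label{EqNu}
H(A)\cdot\nu(\eta,w)=A(\eta,w)\quad\text{for all }A\in\cQ.
\end{equation}
Using a right inverse of $H$, we extend $\nu$ to a symmetric bilinear map on $\R^n$. Let $\cC$ be the linear span of the \emph{plane waves}
\[
c_{\eta,w}(x)=\tfrac16(\eta_ix^i)^3\,\nu(\eta,w),\qquad(\eta,w)\in Z\text{ real}.
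\]

\subsection{Formal solutions and the linearized equation}\label{SubsecFormal}

\begin{lemma}\label{LemFormal}
For every $c\in\cC$, there is a smooth map
\[
u_0(x)=\bigl(x+\mathcal O(|x|^3),\ \tfrac12H_{ij}x^ix^j+c(x)+\mathcal O(|x|^4)\bigr)\in\R^n\times\R^{N-n}
\]
such that $\Phi(u_0)-g_0$ vanishes to infinite order at $0$.
\end{lemma}

\begin{proof}
By Borel's lemma, it suffices to find a formal series $u_0=(x+t,h)$ with homogeneous terms $t^{(k)}$, $k\geq3$, and $h^{(k)}$, $k\geq2$, where $h^{(2)}=\frac12H_{ij}x^ix^j$. Lowering the index of $t$ with $g_0$, the equation reads
\[
\pa_it_j+\pa_jt_i+g_0(\pa_it,\pa_jt)+\pa_ih\cdot\pa_jh=0.
\]
In degree $2$ it is solved by $t^{(3)}_j=-\frac16\lambda_{jkli}x^kx^lx^i$. In degree $k\geq3$, put $y_j=t_j^{(k+1)}+h^{(k)}\cdot\pa_jh^{(2)}$. The equation becomes
\begin{equation}\label{EqFormal}
\pa_iy_j+\pa_jy_i+F_{ij}=2h^{(k)}\cdot H_{ij},
\end{equation}
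where $F$ is determined by the previous steps, and $F=0$ for $k=3$. By \eqref{EqNu}, the case $k=3$ is solved by $h^{(3)}=c_{\eta,w}$ and $y=\frac1{24}(\eta_ix^i)^4w$. By linearity, we can prescribe $h^{(3)}=c$.

For $k\geq4$, we can solve \eqref{EqFormal} for $h^{(k)}$ provided that $2A_l^{ij}\pa_iy_j=-A_l^{ij}F_{ij}$ for all $l$. The map $y\mapsto(A_l^{ij}\pa_iy_j)_l$, from homogeneous polynomials of degree $k+1$ to those of degree $k$, is surjective. Indeed, under the duality between polynomials and constant coefficient operators, its transpose is $a(\xi)\mapsto\ell_\bA(\xi)a(\xi)$. This is injective, since $\ell_\bA(\xi)$ is injective for almost every $\xi$.
\end{proof}

We next recall the reduction of the linearized equation \cite{BGY}. For a map $u$, consider at each point
\begin{equation}\label{EqOsc}
\R^n\oplus\cQ\ni(b,A)\mapsto b^j\pa_ju+A^{ij}\pa_i\pa_ju\in\R^N.
\end{equation}
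For $u=u_0$ and $x=0$ this is $(b,A)\mapsto(b,H(A))$, which is surjective with kernel $0\oplus E$. For nearby values of $(\pa u,\pa^2u)$, the kernel thus has a basis $(b_l[u],A_l[u])$, $l\leq m$, which depends smoothly on $(\pa u,\pa^2u)$ and reduces to $(0,A_l)$ at the reference point. The linear equations
\[
W\cdot\pa_ju=v_j,\qquad W\cdot\pa_i\pa_ju=z_{ij}=z_{ji}
\]
have a solution $W\in\R^N$ if and only if $b_l^j[u]v_j+A_l^{ij}[u]z_{ij}=0$ for all $l$. It is then given by $W=\mathsf B[u](v,z)$, where the matrix $\mathsf B[u]$ depends smoothly on $(\pa u,\pa^2u)$.

Fix a cutoff $\chi_0\in\CIc(\R^n)$ with small support which is $1$ near $0$. For $u-u_0$ small in $C^2$, define
\[
(P_uv)_l=\chi_0\bigl(A_l^{ij}[u]\pa_iv_j+b_l^j[u]v_j\bigr).
\]
Let $F$ be a symmetric $2$-tensor. On an open set where $\chi_0=1$, suppose that
\begin{equation}\label{EqRed}
\begin{gathered}
(P_uv)_l=\tfrac12\chi_0A_l^{ij}[u]F_{ij},\\
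z_{ij}=\tfrac12(\pa_iv_j+\pa_jv_i-F_{ij}),\qquad W=\chi_0\mathsf B[u](v,z).
\end{gathered}
\end{equation}
Then, on this set,
\begin{equation}\label{EqLin}
(\Phi'(u)W)_{ij}=\pa_iW\cdot\pa_ju+\pa_jW\cdot\pa_iu=\pa_iv_j+\pa_jv_i-2z_{ij}=F_{ij}.
\end{equation}

\subsection{The choice of the cubic term}\label{SubsecCubic}

\begin{prop}\label{PropAdm}
There is $c\in\cC$ for which $P_{u_0}$ is admissible.
\end{prop}

\begin{proof}
We have $\ell(x,\xi)a=\sum_la_lA_l[u_0](x)\xi$, so $\ell(0,\cdot)=\ell_\bA$. By Lemma~\ref{LemGeneric}(1), we only need to arrange (H) on the finite set $\Sigma_2$, which we may assume to be non-empty.

Fix $\omega\in\Sigma_2$, a basis $Q_1,Q_2$ of $K\subset E$, and a basis $v_1,v_2$ of the plane from Lemma~\ref{LemGeneric}(2). Extend $Q_\gamma$ to the corresponding constant linear combination $Q_\gamma(x)$ of the $A_l[u_0]$. The matrix in (H) has the entries $\sigma_{\alpha\gamma}=Q_\gamma(x)(\xi,v_\alpha)$, and $\pa_\xi\sigma_{\alpha\gamma}=Q_\gamma v_\alpha$ at $x=0$. Differentiating the $\R^{N-n}$ component of the relation which defines the kernel of \eqref{EqOsc}, we get
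\[
H(\pa_kQ_\gamma)=-Q_\gamma^{ij}\pa_i\pa_j\pa_kc\quad\text{at }x=0.
\]
Since $(\omega,v_\alpha)\in Z$, \eqref{EqNu} gives
\[
\pa_{x_k}\sigma_{\alpha\gamma}(0,\omega)=-\nu(\omega,v_\alpha)\cdot Q_\gamma^{ij}\pa_i\pa_j\pa_kc.
\]
The Poisson brackets of the entries at $(0,\omega)$ are therefore linear in $c$, and the quantities \eqref{EqInv} are quadratic forms $\fd_\omega$, $\Pf_\omega$ on $\cC$.

For $c=c_{\eta,w}$, put $\kappa_\alpha=\nu(\omega,v_\alpha)\cdot\nu(\eta,w)$ and
\[
X_{\alpha\gamma}=Q_\gamma(\eta,v_\alpha),\qquad Y_{\alpha\gamma}=\kappa_\alpha Q_\gamma(\eta,\eta).
\]
Then $\pa_x\sigma_{\alpha\gamma}=-Y_{\alpha\gamma}\eta$, and so
\begin{equation}\label{EqWedge}
\{\sigma_{\alpha\gamma},\sigma_{\alpha'\gamma'}\}=Y_{\alpha\gamma}X_{\alpha'\gamma'}-X_{\alpha\gamma}Y_{\alpha'\gamma'}.
\end{equation}
With $Q=z_1Q_1+z_2Q_2$, the form \eqref{EqForm} equals $Q(\eta,\eta)\,Q(\eta,\kappa_1v_2-\kappa_2v_1)$, a product of two real linear forms in $z$. Hence $\fd_\omega(c_{\eta,w})=\Delta_\omega(\eta,w)^2$, where
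\[
\Delta_\omega(\eta,w)=\det\begin{pmatrix}Q_1(\eta,\eta)&Q_2(\eta,\eta)\\Q_1(\eta,\kappa_1v_2-\kappa_2v_1)&Q_2(\eta,\kappa_1v_2-\kappa_2v_1)\end{pmatrix}
\]
is a bihomogeneous polynomial.

We claim that $\Delta_\omega$ does not vanish identically on $Z$, and that $\Pf_\omega$ does not vanish identically on $\cC$. We test both on the points
\[
(\eta,w)=(y_1v_1+y_2v_2,\omega),
\]
which lie in $Z$ because the $A_l$ are symmetric. Write $c_y,X_y,Y_y$ for the corresponding objects. Here $\kappa=\mathsf Gy$, where $\mathsf G$ is the Gram matrix of $\nu(\omega,v_1),\nu(\omega,v_2)$. It is invertible, because $v\mapsto\nu(\omega,v)$ is injective on $K'$ by \eqref{EqNu}. By \eqref{EqWedge},
\[
\Pf_\omega(c_y+c_{y'})=\pm\det(X_y,X_{y'},Y_y,Y_{y'}),
\]
where the $2\times2$ matrices are regarded as vectors in $\R^4$.

To see that this polynomial in $(y,y')$ and the polynomial $\Delta_\omega$ in $y$ are non-zero, we may use complex bases $(v_\alpha)$ and $(Q_\gamma)$, since a change of bases multiplies both by non-zero constants. A pencil of binary quadratic forms without a common root is spanned over $\C$ by two squares. So we can assume that $Q_\gamma(\eta,\eta)=y_\gamma^2$. Then
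\[
X_y=\begin{pmatrix}y_1&0\\0&y_2\end{pmatrix},\qquad
Y_y=\begin{pmatrix}\kappa_1y_1^2&\kappa_1y_2^2\\ \kappa_2y_1^2&\kappa_2y_2^2\end{pmatrix},\qquad
\Delta_\omega=y_1y_2\,(y^T\mathsf Gy)\not\equiv0.
\]
The off-diagonal entries of $Y_y$ are non-zero cubic forms, divisible by $y_2^2$ and $y_1^2$ respectively, and so they are linearly independent. For generic $y,y'$, the matrices $X_y,X_{y'}$ therefore span the diagonal matrices, and $Y_y,Y_{y'}$ are independent modulo these. This proves the claim.

As $Z$ is irreducible, the product $\prod_{\omega\in\Sigma_2}\Delta_\omega$ does not vanish identically on $Z$. Moreover, $Z$ is smooth, defined over $\R$, and has a real point, so its real points are Zariski dense. Hence there is a real plane wave $c_{\eta,w}$ at which all $\fd_\omega$ are positive. The set where all $\fd_\omega>0$ is thus open and non-empty in $\cC$, and it is not covered by the zero sets of the finitely many non-zero polynomials $\Pf_\omega$.
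\end{proof}

\begin{rmk}\label{RmkHigh}
If one takes $m=n\geq6$, then $\Sigma_2$ generically has dimension $n-5$ unless it is empty. The function $\omega\mapsto\Delta_\omega$ may then have zeros on $\Sigma_2$, and the proof breaks down.
\end{rmk}

\section{Solving the embedding equation}\label{SecSolve}

\subsection{The iteration}

Fix $u_0$ as in Proposition~\ref{PropAdm}, and take $\delta,\eps,d$ from Theorem~\ref{ThmLinear} with $P^0=P_{u_0}$. Decrease $\delta$ so that $\chi_0=1$ on $B=B_\delta$. The solution in Theorem~\ref{ThmLinear} may depend on $s$, so instead of quoting an implicit function theorem we run Moser's scheme \cite{Moser} directly, letting $s$ increase slowly.

\begin{thm}\label{ThmNM}
Let $s_0=8(n+d+10)$. There is $\eps_0\in(0,1]$ such that every smooth symmetric $2$-tensor $g'$ on $\overline B$ with $\|g'-\Phi(u_0)\|_{H^{s_0}(B)}\leq\eps_0$ equals $\Phi(u)$ for some $u\in C^\infty(\overline B;\R^N)$.
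\end{thm}

\begin{proof}
Choose $\eps_1\in(0,1)$ such that $\|U\|_{C^{d+2}}\leq\eps_1$ implies that $P_{u_0+U}$ is defined and $\|P_{u_0+U}-P^0\|_{C^d}\leq\eps$. Below, the constants $C_s$ and $\Theta_s$ depend on $g'$ only through a bound for $\|g'\|_{H^s(B)}$.

We first describe one step. Let $s\geq s_0$ be even, let $\theta\geq1$, and suppose that $u=u_0+U$ with $U\in L^2(\R^n;\R^N)$ and
\begin{equation}\label{EqHyp}
\operatorname{supp}\widehat U\subset\{|\xi|\leq\theta\},\qquad\|U\|_{C^{d+2}}\leq\eps_1,\qquad\|g'-\Phi(u)\|_{L^2(B)}\leq\theta^{-s/4}.
\end{equation}
By Bernstein's inequality, $\|U\|_{C^{d+2+j}}\leq C_j\theta^j$. By the chain rule, the coefficients in \eqref{EqRed}, including those of $P_u$, are $\mathcal O(\theta^j)$ in $C^{d+j}$. Using an extension operator which is bounded on all $H^k(B)$, $k\geq0$, we extend $g'-\Phi(u)$ to a tensor $F$ on $\R^n$ with
\[
\|F\|_0\leq C\theta^{-s/4},\qquad\|F\|_s\leq C_s\theta^s.
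\]
We apply Theorem~\ref{ThmLinear}, using the product estimate $\|af\|_k\leq C_k(\|a\|_{C^0}\|f\|_k+\|a\|_{C^k}\|f\|_0)$. This gives a solution $v$ of the first equation in \eqref{EqRed} on $B$ with $\|v\|_0\leq C_s\theta^{-s/4}$ and $\|v\|_s\leq C_s\theta^s$. By interpolation, $\|v\|_1\leq C_s\theta^{5/4-s/4}$. By \eqref{EqLin}, the resulting $W$ satisfies $\Phi'(u)W=F$ in $B$, and
\[
\|W\|_0\leq C_s\theta^{5/4-s/4},\qquad\|W\|_{s-1}\leq C_s\theta^s.
\]

Let $\theta'=\theta^{3/2}$, and let $W'$ be the Fourier truncation of $W$ to $|\xi|\leq\theta'$. As $\Phi$ is quadratic,
\[
g'-\Phi(u+W')=\Phi'(u)(W-W')-\Phi(W')\quad\text{in }B.
\]
The $L^2(B)$ norm of the right hand side is at most
\[
C(\theta')^{2-s}\|W\|_{s-1}+C(\theta')^{2+n/2}\|W\|_0^2\leq C_s\theta^{n+6-s/2}.
\]
Since $s\geq8(n+8)$, there is $\Theta_s$ such that for $\theta\geq\Theta_s$ we have $\|W'\|_0\leq\theta^{2-s/4}$ and
\begin{equation}\label{EqStep}
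\|g'-\Phi(u+W')\|_{L^2(B)}\leq(\theta')^{-(s+2)/4},\qquad\|W'\|_{C^k}\leq C'_k\theta^{2k+n+2-s/4}
\end{equation}
for all $k$. The second bound is Bernstein's inequality, so $C'_k$ depends only on $k$ and $n$.

Now start from $U_0=0$ and $s_0$, and put $\theta_j=\theta_0^{(3/2)^j}$. We choose $\theta_0\geq\Theta_{s_0}$ so large that $C'_{d+2}\sum_j\theta_j^{-1}\leq\eps_1$; this can be done uniformly for $\|g'-\Phi(u_0)\|_{H^{s_0}(B)}\leq1$. Let $\eps_0=\theta_0^{-s_0/4}$. Given $U_j$ and $s_j$, define $U_{j+1}=U_j+W'$ by the step above. Put $s_{j+1}=s_j+2$ if $\theta_{j+1}\geq\Theta_{s_j+2}$, and $s_{j+1}=s_j$ otherwise.

By \eqref{EqStep} and the choice of $s_0$, we have $\|U_{j+1}-U_j\|_{C^{d+2}}\leq C'_{d+2}\theta_j^{-1}$. Hence \eqref{EqHyp} and the inequality $\theta_j\geq\Theta_{s_j}$ hold at every step. Since $\theta_j\to\infty$, also $s_j\to\infty$. By \eqref{EqStep}, $u_0+U_j$ therefore converges in $C^k(\overline B)$ for every $k$, and the limit $u$ solves $\Phi(u)=g'$.
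\end{proof}

\subsection{Proofs of Theorems~\ref{ThmJanet} and \ref{ThmGeneral}}

Choose coordinates centered at the given point, and apply the construction of \S\ref{SecFlat} with $g_0=g(0)$. The metrics $g^\tau_{ij}(x)=g_{ij}(\tau x)$ converge to $g_0$ in $C^\infty(\overline B)$ as $\tau\to0$. Let $\chi\in\CIc(B)$ be $1$ near $0$, and for $t\in(0,1)$ put
\[
g'=\Phi(u_0)+\chi(x/t)\bigl(g_0-\Phi(u_0)\bigr)+\chi(x/t)(g^\tau-g_0).
\]
By Lemma~\ref{LemFormal}, the second summand tends to $0$ in $C^\infty$ as $t\to0$. Choosing first $t$ and then $\tau$ small, we can therefore apply Theorem~\ref{ThmNM}. We obtain a smooth map $u$ with $\Phi(u)=g'=g^\tau$ near $0$. Then $x\mapsto\tau u(x/\tau)$ solves \eqref{EqEmb} near $0$. It is an immersion because $g$ is non-degenerate, and so it is an embedding of a smaller neighborhood. This proves Theorem~\ref{ThmGeneral}. Theorem~\ref{ThmJanet} is the case $n=4,5$ with $g$ positive definite.\qed

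\end{document}
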